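\documentclass{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm,fullpage,algorithm,hyperref}
\usepackage[noend]{algpseudocode}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\EX}{\mathbb{E}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cube}{\{0,1\}^d}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\T}{\mathsf{T}}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\capt}{cap}
\algrenewcommand\algorithmicrequire{\textbf{Input:}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{observation}[theorem]{Observation}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{claim}[theorem]{Claim}

\title{Directed Isoperimetry with Weighted Violations\\ and Tight Bounds for Monotonicity Testing}
\author{Claude}
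\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We strengthen the directed isoperimetric inequality of Black, Kalemaj, and Raskhodnikova for functions $f\colon\cube\to\RR$. Their inequality counts violated edges. Ours weighs each violation by an arbitrary nondecreasing subadditive function of its size, and it holds with the constant $1/(2\pi)$. One special case is a dimension-free directed $L^1$ Poincar\'e inequality for the Euclidean norm of the gradient. It removes the $\sqrt{\log d}$ loss of Chakrabarty, Chen, Ristic, Seshadhri, and Waingarten (STOC 2025) and proves a conjecture of Ferreira Pinto (RANDOM 2023). Our main tool is a routing theorem: every feasible demand on the directed hypercube with entries in $[-1,1]$ can be met by a flow whose Euclidean norm at each vertex is at most $\pi$.

We use these flows to determine, up to a constant factor, the query complexity of nonadaptive, 1-sided error monotonicity testing of functions with at most $r$ values. For $2^{-d/2}\le\eps\le1/800$, it is $\Theta\big(\frac{r\sqrt d}{\eps^2}\log(1+\frac{\eps\sqrt d}{r})\big)$. Both bounds are new even for Boolean functions. We also give a $\widetilde O(\sqrt d/\eps^2)$-query tester for Boolean functions on hypergrids, improving on $d^{1/2+o(1)}/\eps^2$, and a nonadaptive $O(\sqrt d)$-approximation of the distance to monotonicity.
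\end{abstract}

\section{Introduction}

We study how the distance of a function $f\colon\cube\to\RR$ to monotonicity is controlled by the edges along which $f$ decreases. For Boolean functions, Khot, Minzer, and Safra~\cite{KMS} proved a directed version of Talagrand's isoperimetric inequality~\cite{Tal}, and Pallavoor, Raskhodnikova, and Waingarten~\cite{PRW} removed a logarithmic factor from it. We call the result the KMS inequality. Black, Kalemaj, and Raskhodnikova~\cite{BKR} extended it to real-valued functions under Hamming distance. Chakrabarty et al.~\cite{CCRSW} extended it to real-valued functions under $L^1$ distance, losing a factor of $\sqrt{\log d}$. Both extensions are reductions to the Boolean case.

Our main result is a single inequality that contains both extensions and has no dependence on the dimension. Its proof is short and does not use any earlier isoperimetric inequality, so it also reproves the KMS inequality. The proof produces weights on the edges of the hypercube. With these weights we analyze a monotonicity tester, and we show that its query complexity is optimal up to a constant factor among nonadaptive testers with 1-sided error.

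\subsection{Isoperimetric Inequalities with Weighted Violations}

Order $\cube$ coordinatewise by $\preceq$. An \emph{edge in direction $i$} is a pair $(x,y)$ with $x_i=0$, $y_i=1$, and all other coordinates equal. A function $g$ is \emph{monotone} if $x\preceq y$ implies $g(x)\le g(y)$. A pair $x\prec y$ is \emph{violated} by $f$ if $f(x)>f(y)$, and $\cS_f^-$ denotes the set of violated edges. The size of the violation on an edge $e=(x,y)$ is $v_f(e)=(f(x)-f(y))_+$, where $z_+=\max(z,0)$.

A \emph{cost} is a nondecreasing function $\omega\colon[0,\infty)\to[0,\infty)$ with $\omega(0)=0$ and $\omega(s+t)\le\omega(s)+\omega(t)$. Examples are the \emph{Hamming cost} $\mathbf 1[t>0]$, the \emph{linear cost} $t$, the powers $t^a$ for $0<a<1$, and $\min(t,1)$. Define
\[
\eps_\omega(f)=\inf_{g\text{ monotone}}\ \EX_{x\sim\cube}\big[\omega(|f(x)-g(x)|)\big].
\]
For the Hamming cost this is the usual distance to monotonicity, which we write as $\eps(f)$.

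As in the robust inequalities of~\cite{KMS,BKR}, an adversary colors the violated edges red and blue. A red edge is \emph{charged} to its lower endpoint and a blue edge to its upper endpoint. Given the coloring, let
\[
I^-_{f,\omega}(x)=\sum_{e\text{ charged to }x}\omega(v_f(e))^2 .
\]

\begin{theorem}[Weighted Isoperimetric Inequality]\label{thm:main}
For every function $f\colon\cube\to\RR$, every cost $\omega$, and every coloring of $\cS_f^-$,
\begin{equation}\label{eq:main}
\EX_{x\sim\cube}\Big[\sqrt{I^-_{f,\omega}(x)}\Big]\ \ge\ \frac{\eps_\omega(f)}{2\pi}.
\end{equation}
If $\omega$ is the linear cost, then, for every $p\in[1,2]$,
\begin{equation}\label{eq:lp}
\Big(\EX_x\big[I^-_{f,\omega}(x)^{p/2}\big]\Big)^{1/p}\ \ge\ \frac1\pi\ \min_{g\text{ monotone}}\Big(\EX_x\big[|f(x)-g(x)|^p\big]\Big)^{1/p}.
\end{equation}
\end{theorem}

For the Hamming cost, \eqref{eq:main} gives Theorems 1.1 and 1.2 of~\cite{BKR} with an explicit constant. The function $1-x_1$ shows that no constant larger than $1$ is possible. With $p=1$ and all edges red, \eqref{eq:lp} is the inequality of~\cite{CCRSW} with $1/\pi$ in place of $\Omega(1/\sqrt{\log d})$. Removing the dependence on $d$ was posed there as an open problem. The case $p=2$ is, up to the constant, the directed $L^2$ Poincar\'e inequality of Fei and Ferreira Pinto~\cite{FF}.

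\paragraph{Euclidean routing.}
A \emph{flow} is a nonnegative function $F$ on the edges. Its divergence $\dv F(x)$ is the total flow leaving $x$ minus the total flow entering $x$. Let $\cK$ be the cone of all divergences of flows. We think of its elements as the feasible demands. The \emph{load} of $F$ at $x$ is
\[
|F|(x)=\Big(\sum_{e\ni x}F(e)^2\Big)^{1/2},
\]
where the sum is over all $d$ edges at $x$. Throughout, norms $\|\cdot\|_q$ and inner products of functions on a finite set are taken with respect to the counting measure.

\begin{theorem}[Euclidean Routing]\label{thm:flow}
For every $\phi\in\cK$, there is a flow $F$ with $\dv F=\phi$ such that $\big\||F|\big\|_q\le\pi\|\phi\|_q$ for all $q\in[2,\infty]$. In particular, if $\|\phi\|_\infty\le1$, then every vertex has load at most $\pi$.
\end{theorem}

Section~\ref{sec:ineq} deduces Theorem~\ref{thm:main} from Theorem~\ref{thm:flow}, which is proved in Section~\ref{sec:flow}. The plan of deriving the KMS inequality from a statement about flows is due to Chakrabarty and Seshadhri~\cite{CS25}, who conjectured a different statement of this kind.

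It is instructive to see why thresholding does not give \eqref{eq:lp}. Applying the KMS inequality to all threshold functions of $f$ bounds the $L^1$ distance by the average over $x$ of $\int_0^\infty|\{e\text{ leaving }x: v_f(e)>t\}|^{1/2}\,dt$. This integral can exceed the Euclidean norm of the violations at $x$ by a factor of order $\sqrt{\log d}$. Instead, we sort a function along the coordinates in a random order, a process also used in~\cite{KMS}, and record the expected amount moved across each edge. The key observation is that sorting a coordinate early changes the value at a vertex at least as much as sorting it last. This bounds the flows at a vertex by the degree-one Fourier coefficients of one function of the \emph{set of sorted coordinates}, and Bessel's inequality applies.

\paragraph{The solid cube.}
For $f\colon[0,1]^d\to\RR$, let $\nabla^-f$ be the vector with entries $\min(\partial_if,0)$. Ferreira Pinto~\cite{F23} conjectured the following inequality, with an unspecified absolute constant, and proved the weaker version in which the gradient is measured in $\ell_1$. We prove it in Section~\ref{sec:solid}.

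\begin{corollary}\label{cor:solid}
Every Lipschitz function $f\colon[0,1]^d\to\RR$ satisfies
\[
\inf_{g\text{ monotone}}\int_{[0,1]^d}|f(z)-g(z)|\,dz\ \le\ \pi\int_{[0,1]^d}\|\nabla^-f(z)\|_2\,dz.
\]
\end{corollary}

\subsection{Applications to Testing and Distance Approximation}

\paragraph{Monotonicity testing.}
A function is \emph{$\eps$-far} from monotone if $\eps(f)\ge\eps$. An \emph{$\eps$-tester with 1-sided error} queries $f$, always accepts if $f$ is monotone, and rejects with probability at least $2/3$ if $f$ is $\eps$-far. It is \emph{nonadaptive} if it chooses all queries in advance. Sampling $O(d/\eps)$ edges suffices for every range~\cite{GGLRS,CS13}. For Boolean functions, the first $o(d)$-query tester~\cite{CS16} was improved in~\cite{CST} and then in~\cite{KMS}, which achieves $\widetilde O(\sqrt d/\eps^2)$ queries. For functions with $r$ values, \cite{BKR} achieves $\widetilde O(\min(r\sqrt d/\eps^2,d/\eps))$. Define
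\[
q^*(d,r,\eps)=\frac{r\sqrt d}{\eps^2}\,\ln\Big(1+\frac{\eps\sqrt d}{r}\Big).
\]
This quantity is always at most $d/\eps$, and it is $\Theta(d/\eps)$ when $\eps\sqrt d=O(r)$.

\begin{theorem}\label{thm:tester}
For all $r\ge2$ and $\eps\in(0,1)$, monotonicity of functions $f\colon\cube\to\RR$ with at most $r$ values has a nonadaptive, 1-sided error $\eps$-tester with $O(q^*(d,r,\eps))$ queries.
\end{theorem}

The analyses in~\cite{KMS,BKR} pass to a nearly regular subgraph of the violated edges, which costs logarithmic factors. In Section~\ref{sec:tester}, we keep all edges and assign each one a walk length proportional to its flow.

\paragraph{A matching lower bound.}
The remaining logarithm is necessary, and so is the dependence on $\eps$.

\begin{theorem}\label{thm:lower}
For all $r\ge2$ and $2^{-d/2}\le\eps\le1/800$, every nonadaptive, 1-sided error $\eps$-tester for monotonicity of functions $f\colon\cube\to[r]$ makes $\Omega(q^*(d,r,\eps))$ queries.
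\end{theorem}

For constant $\eps$, the earlier bounds in this model were $\Omega(\sqrt d)$ for Boolean functions~\cite{FLNRRS} and $\Omega(\min(r\sqrt d,d))$ in general~\cite{BKR}. Examples in~\cite{KMS} indicated that testers that sample pairs need the factor $\eps^{-2}$. By Theorems~\ref{thm:tester} and~\ref{thm:lower}, the complexity for Boolean functions and small constant $\eps$ is $\Theta(\sqrt d\log d)$. The lower bound is proved in Section~\ref{sec:lower}.

\paragraph{Hypergrids.}
For Boolean functions on $[n]^d$, testers with $\widetilde O(\mathrm{poly}(n)\sqrt d/\eps^2)$ queries were given in~\cite{BKKM,BCS23a}. Black, Chakrabarty, and Seshadhri~\cite{BCS23b} then obtained $\eps^{-2}d^{1/2+O(1/\log\log d)}$ queries for all $n$. In Section~\ref{sec:grid}, another sorting argument shows that a suitable random hypercube inside $[n]^d$ retains the distance to monotonicity up to logarithmic factors. This transfers our tester to hypergrids.

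\begin{theorem}\label{thm:grid}
For $n,d\ge2$, monotonicity of functions $f\colon[n]^d\to\RR$ with at most $r$ values has a nonadaptive, 1-sided error $\eps$-tester with $O\big(\frac{r\sqrt d}{\eps^2}\log^2n\,\log^2(nd)\log d\big)$ queries. For Boolean functions, $O\big(\frac{\sqrt d}{\eps^2}\log^5\frac d\eps\big)$ queries suffice, for every $n$.
\end{theorem}

\paragraph{Distance approximation.}
The nonadaptive algorithms of~\cite{PRW,BKR} approximate $\eps(f)$ within a factor of $O(\sqrt{d\log d})$. Section~\ref{sec:approx} gives a simpler estimator that avoids the logarithm.

\begin{theorem}\label{thm:approx}
There is a nonadaptive algorithm that, given $\alpha>0$ and access to $f\colon\cube\to\RR$ with $\eps(f)\ge\alpha$, makes $O(d^{5/2}/\alpha)$ queries and, with probability at least $2/3$, returns a number between $\eps(f)$ and $O(\sqrt d)\cdot\eps(f)$.
\end{theorem}

\subsection{Other Related Work and Open Questions}

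Ferreira Pinto~\cite{F24} proved a directed $L^2$ Poincar\'e inequality on $[0,1]^d$ using a nonlinear heat equation, and~\cite{FF} uses a discrete version of that process. Our integration of biased Fourier coefficients over time resembles proofs of undirected Poincar\'e inequalities by Ben Efraim and Lust-Piquard~\cite{BL} and by Ivanisvili, van Handel, and Volberg~\cite{IVV}. A directed Talagrand inequality on hypergrids, with a different notion of boundary, appears in~\cite{BCS23a}.

Theorem~\ref{thm:lower} covers only nonadaptive testers with 1-sided error. For Boolean functions, nonadaptive testers with 2-sided error need $\widetilde\Omega(\sqrt d)$ queries~\cite{CWX}, and general testers need $\Omega(d^{1/2-c})$ queries for every $c>0$~\cite{CCCPS}. We do not know whether general testers can beat $q^*$. We also leave open the best constants in Theorem~\ref{thm:main}, the right logarithmic factors on hypergrids, and the routing conjectures of~\cite{CS25}.

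\section{The Weighted Isoperimetric Inequality}\label{sec:ineq}

Here we assume Theorem~\ref{thm:flow} and prove Theorem~\ref{thm:main}. For every flow $F$ and function $h$,
\begin{equation}\label{eq:parts}
\langle\dv F,h\rangle=\sum_{e=(x,y)}F(e)\,(h(x)-h(y)).
\end{equation}
By \eqref{eq:parts} and Farkas' lemma, $\cK$ is the polar of the cone of monotone functions. That is, $\phi\in\cK$ if and only if $\langle\phi,g\rangle\le0$ for all monotone $g$.

\begin{claim}[Dual Certificate]\label{clm:dual}
Let $p\in[1,2]$ and $1/p+1/q=1$. Let $g$ be a monotone function minimizing $\|f-g\|_p$. There is $\phi\in\cK$ with $\|\phi\|_q\le1$, $\langle\phi,g\rangle=0$, and $\langle\phi,f\rangle=\|f-g\|_p$.
\end{claim}

\begin{proof}
If $f=g$, take $\phi=0$. Otherwise, separate the cone of monotone functions from the open $\ell_p$ ball of radius $\|f-g\|_p$ around $f$. This gives $\phi\in\cK$ with $\|\phi\|_q=1$ and $\langle\phi,f\rangle\ge\|f-g\|_p$. On the other hand, $\langle\phi,f\rangle\le\langle\phi,f-g\rangle\le\|f-g\|_p$. So equality holds throughout.
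\end{proof}

Routing the certificate for $p=1$ gives weights that work for all costs at once. Item 2 below says that they continue to work when $f$ is changed on a few points. The tester will need this.

\begin{lemma}[Edge Weights]\label{lem:weights}
For every $f\colon\cube\to\RR$, there is a flow $F$ with load at most $\pi$ at every vertex such that:
\begin{enumerate}
\item $\sum_eF(e)\,\omega(v_f(e))\ge2^{d-1}\eps_\omega(f)$ for every cost $\omega$;
\item $\sum_{e\in\cS^-_{f'}}F(e)\ge2^{d-1}\eps(f)-|\{x:f'(x)\ne f(x)\}|$ for every $f'\colon\cube\to\RR$.
\end{enumerate}
\end{lemma}

\begin{proof}
Take $g$ and $\phi$ from Claim~\ref{clm:dual} with $p=1$. Since $\|\phi\|_\infty\le1$ and $\langle\phi,f-g\rangle=\|f-g\|_1$, we have $\phi(x)=\sgn(f(x)-g(x))$ wherever $f(x)\ne g(x)$. Let $F$ be the flow given by Theorem~\ref{thm:flow} for $\phi$. With $h=g$, all terms on the right of \eqref{eq:parts} are nonpositive, and their sum is $0$. Hence $g(x)=g(y)$ on every edge $(x,y)$ that carries flow.

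Fix a cost $\omega$ and let $\psi(z)=\sgn(z)\,\omega(|z|)$. Then
\[
\psi(a)-\psi(b)\le2\,\omega((a-b)_+)\qquad\text{for all }a,b\in\RR.
\]
If $a\le b$, this holds because $\psi$ is nondecreasing. If $a>b$ and $ab\ge0$, it follows from subadditivity. If $a>0>b$, it follows from $|a|,|b|\le a-b$. Now apply \eqref{eq:parts} to $h=\psi(f'-g)$. Since $g$ is constant on each edge that carries flow,
\begin{equation}\label{eq:cert}
\langle\phi,\psi(f'-g)\rangle\le2\sum_eF(e)\,\omega(v_{f'}(e)).
\end{equation}
For $f'=f$, the left side is $\sum_x\omega(|f(x)-g(x)|)\ge2^d\eps_\omega(f)$, which proves item 1. For the Hamming cost, changing one value of $f'$ changes the left side by at most $2$, which proves item 2.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Group the violated edges by the vertex to which they are charged. For any flow $F$, the Cauchy--Schwarz inequality gives
\begin{equation}\label{eq:cs}
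\sum_eF(e)\,\omega(v_f(e))\le\sum_x|F|(x)\sqrt{I^-_{f,\omega}(x)}.
\end{equation}
Together with item 1 of Lemma~\ref{lem:weights}, this proves \eqref{eq:main}. For \eqref{eq:lp}, take $g$ and $\phi$ from Claim~\ref{clm:dual} and route $\phi$ by Theorem~\ref{thm:flow}. By \eqref{eq:parts}, \eqref{eq:cs}, and H\"older's inequality,
\[
\|f-g\|_p=\langle\phi,f\rangle\le\sum_eF(e)\,v_f(e)\le\big\||F|\big\|_q\,\Big\|\sqrt{I^-_{f,\omega}}\Big\|_p\le\pi\,\Big\|\sqrt{I^-_{f,\omega}}\Big\|_p.\qedhere
\]
\end{proof}

\section{Euclidean Routing: Proof of Theorem~\ref{thm:flow}}\label{sec:flow}

Section~\ref{sec:sort} collects the properties of sorting that we need. Section~\ref{sec:random} bounds the load of the flow produced by sorting in a random order. Section~\ref{sec:all} shows that the demands met by such flows are dense in $\cK$.

\subsection{Sorting Operators and Their Properties}\label{sec:sort}

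The following operators go back to~\cite{GGLRS,DGLRRS}.

\begin{definition}[Sorting Operator]
For $u\colon\cube\to\RR$ and $i\in[d]$, define $\T_iu$ by setting, for every edge $e=(x,y)$ in direction $i$,
\[
\T_iu(x)=\min(u(x),u(y))=u(x)-v_u(e),\qquad \T_iu(y)=\max(u(x),u(y))=u(y)+v_u(e).
\]
\end{definition}

\begin{claim}[Properties of Sorting]\label{clm:sort}\leavevmode
\begin{enumerate}
\item $\T_i$ fixes monotone functions, and $u\le w$ pointwise implies $\T_iu\le\T_iw$.
\item $\sum_x\Psi(\T_iu(x)-\T_iw(x))\le\sum_x\Psi(u(x)-w(x))$ for every convex $\Psi\colon\RR\to\RR$. In particular, $\T_i$ is nonexpansive in every norm $\|\cdot\|_q$.
\item Applying all of $\T_1,\dots,\T_d$, in any order, produces a monotone function.
\end{enumerate}
\end{claim}

\begin{proof}
Item 1 is immediate. For item 2, consider one edge. If $a\le a'$ and $b\le b'$, then $a-b$ and $a'-b'$ lie between $a-b'$ and $a'-b$ and have the same sum as these two numbers. Hence $\Psi(a-b)+\Psi(a'-b')\le\Psi(a-b')+\Psi(a'-b)$.

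For item 3, note that $\T_ju$ violates no edge in direction $j$. For $i\ne j$, the operator $\T_i$ acts on the two half-cubes $x_j=0$ and $x_j=1$ as the same order-preserving map, so it maintains this property.
\end{proof}

\begin{claim}[Sorting Early]\label{clm:early}
Let $e=(x,y)$ be an edge in direction $i$, and let $B$ be a composition of sorting operators other than $\T_i$. For every function $w$,
\[
Bw(x)-B\T_iw(x)\ge v_{Bw}(e)\qquad\text{and}\qquad B\T_iw(y)-Bw(y)\ge v_{Bw}(e).
\]
\end{claim}

\begin{proof}
Let $w_0,w_1$ be the restrictions of $w$ to the half-cubes on which coordinate $i$ is $0$ and $1$, viewed as functions of the other coordinates. The corresponding restrictions of $\T_iw$ are $\min(w_0,w_1)$ and $\max(w_0,w_1)$. The operator $B$ acts on each half separately and preserves order, so $B\min(w_0,w_1)\le\min(Bw_0,Bw_1)$. Therefore,
\[
B\T_iw(x)\le\min(Bw(x),Bw(y))=Bw(x)-v_{Bw}(e).
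\]
The second inequality follows in the same way from $B\max(w_0,w_1)\ge\max(Bw_0,Bw_1)$.
\end{proof}

\subsection{The Flow of a Random Sort}\label{sec:random}

For $R\subseteq[d]$, let $\T_R$ be the composition of the operators $\T_i$, $i\in R$, in a uniformly random order. Define $Pu=\EX[\T_{[d]}u]$. By Claim~\ref{clm:sort}, $Pu$ is monotone, $P0=0$, and $P$ is nonexpansive in $\|\cdot\|_2$.

\begin{lemma}[Load of a Random Sort]\label{lem:random}
For every $u\colon\cube\to\RR$, there is a flow $F_u$ with $\dv F_u=u-Pu$ and $\big\||F_u|\big\|_q\le\pi\|u-Pu\|_q$ for all $q\in[2,\infty]$.
\end{lemma}

\begin{proof}
Give each coordinate an independent uniform time in $[0,1]$. Starting from $u$, sort the coordinates in order of time. For an edge $e$ in direction $i$, let $F_u(e)=\EX[v_w(e)]$, where $w$ is the function just before coordinate $i$ is sorted. That step moves the amount $v_w(e)$ from the lower endpoint of $e$ to the upper one. Hence $\dv F_u=u-Pu$.

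Let $R_t\subseteq[d]$ contain each coordinate independently with probability $t$. Given that coordinate $i$ has time $t$, the set of earlier coordinates is distributed as $R_t\setminus\{i\}$, and their order is uniform. Thus,
\begin{equation}\label{eq:Fint}
F_u(e)=\int_0^1\EX\big[v_{\T_{R_t\setminus\{i\}}u}(e)\big]\,dt.
\end{equation}

Fix a vertex $z$, and let $e_i$ be the edge at $z$ in direction $i$. Define
\[
\Phi(R)=\EX[\T_Ru(z)]-Pu(z),\qquad b_i(t)=\EX\big[\Phi(R_t\cup\{i\})-\Phi(R_t\setminus\{i\})\big].
\]
Let $i\notin R$. A uniform order of $R\cup\{i\}$ is obtained by inserting $i$ at a uniform position into a uniform order of $R$. Apply Claim~\ref{clm:early}, where $w$ is the function just before this position and $B$ consists of the sorts after it. Taking expectations,
\[
\EX\big[v_{\T_Ru}(e_i)\big]\le(2z_i-1)\big(\Phi(R\cup\{i\})-\Phi(R)\big).
\]
The sign $2z_i-1$ does not depend on $R$. So \eqref{eq:Fint} gives $F_u(e_i)\le\int_0^1|b_i(t)|\,dt$.

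For $0<t<1$, the random variables $\chi_i=(\mathbf 1[i\in R_t]-t)/\sqrt{t(1-t)}$ are orthonormal, and $\EX[\Phi(R_t)\chi_i]=\sqrt{t(1-t)}\,b_i(t)$. By the inequalities of Bessel and Jensen,
\[
t(1-t)\sum_ib_i(t)^2\le\EX[\Phi(R_t)^2]\le G_t(z)^2,\qquad\text{where }G_t(z)=\Big(\EX\big[(\T_{R_t}u(z)-Pu(z))^2\big]\Big)^{1/2}.
\]
The triangle inequality for the Euclidean norm now yields
\begin{equation}\label{eq:point}
|F_u|(z)\le\int_0^1\frac{G_t(z)}{\sqrt{t(1-t)}}\,dt.
\end{equation}

Since $Pu$ is monotone, every sorting operator fixes it. For $2\le q<\infty$, Jensen's inequality and item 2 of Claim~\ref{clm:sort} therefore give
\[
\|G_t\|_q^q\le\EX\,\|\T_{R_t}u-Pu\|_q^q\le\|u-Pu\|_q^q.
\]
Take $\ell_q$ norms in \eqref{eq:point} and use $\int_0^1dt/\sqrt{t(1-t)}=\pi$. The case $q=\infty$ follows by letting $q\to\infty$.
\end{proof}

\subsection{Meeting an Arbitrary Demand}\label{sec:all}

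It remains to solve $u-Pu=\phi$ approximately. We use the regularization that is standard for nonexpansive maps.

\begin{proof}[Proof of Theorem~\ref{thm:flow}]
Let $\phi\in\cK$ and $\lambda>0$. The map $u\mapsto(\phi+Pu)/(1+\lambda)$ is a strict contraction in $\|\cdot\|_2$, so it has a fixed point $u_\lambda$. With $w_\lambda=\lambda u_\lambda$, we have
\[
u_\lambda-Pu_\lambda=\phi-w_\lambda.
\]
Since $\|Pu_\lambda\|_2\le\|u_\lambda\|_2$, the inner product of the left side with $u_\lambda$ is nonnegative. Hence $\|w_\lambda\|_2^2\le\langle\phi,w_\lambda\rangle$, and in particular $\langle\phi,w_\lambda\rangle\ge0$. Since $Pu_\lambda$ is monotone, $\langle\phi,Pu_\lambda\rangle\le0$. Therefore,
\[
\|w_\lambda\|_2^2\le\lambda\langle\phi,u_\lambda\rangle\le\lambda\langle\phi,u_\lambda-Pu_\lambda\rangle=\lambda\langle\phi,\phi-w_\lambda\rangle\le\lambda\|\phi\|_2^2.
\]
Thus $u_\lambda-Pu_\lambda\to\phi$ as $\lambda\to0$. By Lemma~\ref{lem:random}, the flows $F_{u_\lambda}$ stay bounded, so they converge along some sequence $\lambda\to0$. The limit is a flow with divergence $\phi$ that satisfies all the required bounds.
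\end{proof}

\section{Testing Monotonicity on the Hypercube}\label{sec:tester}

We now prove Theorem~\ref{thm:tester}. Like the testers of~\cite{CS16,KMS,BKR}, ours compares two points of a random upward walk. Let $j_1,j_2,\dots$ be independent uniform elements of $[d]$. For $x\in\cube$, let $x^{[k]}$ be $x$ with coordinates $j_1,\dots,j_k$ set to $1$. We use the same sequence for all starting points, so that edges can be translated along the walk. Translations of violated edges were used earlier in~\cite{BCS23b}.

\begin{definition}[Pair Test]
Let $L$ be a power of $2$ and $\tau\in\{1,2,4,\dots,L\}$. The \emph{$(L,\tau)$-test} samples the sequence $(j_l)$, a uniform $x\in\cube$, and a uniform $k\in\{0,\dots,2L-1\}$. It rejects if $f(x^{[k]})>f(x^{[k+\tau]})$. Let $\rho_\tau$ be its rejection probability.
\end{definition}

\begin{algorithm}[h]
\caption{Monotonicity tester for functions with at most $r$ values}\label{alg:tester}
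\begin{algorithmic}[1]
\Require Parameters $d,r,\eps$; oracle access to $f\colon\cube\to\RR$.
\If{$\eps\sqrt d<500r$}
\State Sample $\lceil2\pi d/\eps\rceil$ uniform edges, and \textbf{reject} if one is violated.
\Else
\State Let $L$ be the largest power of $2$ that is at most $\eps\sqrt d/(500r)$.
\For{$\tau\in\{1,2,4,\dots,L\}$}
\State Run the $(L,\tau)$-test $\lceil64\pi d/(\eps L)\rceil$ times, and \textbf{reject} if some run rejects.
\EndFor
\EndIf
\State \textbf{accept}.
\end{algorithmic}
\end{algorithm}

\begin{fact}[\cite{FLNRRS}]\label{fact:cover}
For a real-valued function $f$ on a finite partially ordered set $X$, the minimum size of a set that meets every violated pair is $\eps(f)\,|X|$.
\end{fact}

By Fact~\ref{fact:cover}, relabeling the values in an order-preserving way does not change $\eps(f)$. So we assume that $f$ takes values in $[r]$. The analysis rests on the following lemma.

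\begin{lemma}\label{lem:reject}
If $L\le\eps(f)\sqrt d/(500r)$, then $\displaystyle\sum_{\tau\in\{1,2,4,\dots,L\}}\rho_\tau\ge\frac{\eps(f)\,L}{32\pi d}$.
\end{lemma}

The lemma is immediate if $\rho_1\ge1/\sqrt d$. In the next two subsections, we assume its hypothesis and $\rho_1<1/\sqrt d$.

\subsection{Bounding the Number of Changes Along a Walk}

Let $A(x)$ be the expected number of $k\in\{0,\dots,2L-1\}$ with $f(x^{[k]})\ne f(x^{[k+1]})$, and let $\bar A=\EX_x[A(x)]$. The next claim takes the place of the persistence bounds of~\cite{KMS,BKR}.

\begin{claim}\label{clm:changes}
$\bar A\le4rL/\sqrt d\le\eps(f)/125$.
\end{claim}

\begin{proof}
Each ascent of $f$ along the walk gains at least $1$, and each descent loses at most $r-1$. So the number of changes is at most $f(x^{[2L]})-f(x)$ plus $r$ times the number of descents. For uniform $x$, the expected number of descents is $2L\rho_1\le2L/\sqrt d$.

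Put $m=2L\le\sqrt d$. Let $R=\{j_1,\dots,j_m\}$, and let $R'$ be an independent copy of $R$. The density of $x^{[m]}$ with respect to the uniform distribution is $z\mapsto\EX_R[2^{|R|}\prod_{i\in R}z_i]$. Its second moment is
\[
\EX\big[2^{|R\cap R'|}\big]\le(1+m/d)^m\le e^{m^2/d}\le1+2m^2/d,
\]
because, given $R'$, each $j_l$ lies in $R'$ independently with probability at most $m/d$. By Cauchy--Schwarz, $x^{[m]}$ is within total variation distance $m/\sqrt d$ of uniform. Hence $\EX[f(x^{[m]})-f(x)]\le2rL/\sqrt d$, and the claim follows.
\end{proof}

\subsection{From Edge Weights to Walk Lengths}

\begin{proof}[Proof of Lemma~\ref{lem:reject}]
Let $F$ be the flow from Lemma~\ref{lem:weights}. For each edge $e$, let $\tau(e)$ be the least element of $\{1,2,4,\dots\}$ that is at least $LF(e)/\pi$. Since $F(e)\le\pi$, we have $\tau(e)\le L$. Also,
\begin{equation}\label{eq:tau}
F(e)\le\frac{\pi\tau(e)}L\qquad\text{and}\qquad\tau(e)-1\le\frac{2LF(e)}\pi.
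\end{equation}
Let $J(x,\tau)$ be the set of directions of the edges $e$ that leave $x$ and have $\tau(e)=\tau$. If $\tau\ge2$, each such edge has $F(e)>\pi\tau/(2L)$, so the bound on the load gives $|J(x,\tau)|\le4L^2/\tau^2$. Thus, for every $\tau$,
\begin{equation}\label{eq:miss}
(\tau-1)\,|J(x,\tau)|/d\le2L^2/d\le1/2.
\end{equation}

For an edge $e=(x,y)$ with $\tau=\tau(e)$ and for $0\le k<L$, define four events:
\begin{align*}
V_{e,k}&:\ f(x^{[k]})>f(y^{[k]}); & M_{e,k}&:\ j_{k+1},\dots,j_{k+\tau-1}\notin J(x,\tau);\\
C_{e,k}&:\ f(y^{[k]})\ne f(y^{[k+\tau-1]}); & W_{e,k}&:\ M_{e,k}\text{ holds and }f(x^{[k]})>f(y^{[k+\tau-1]}).
\end{align*}
The events $V_{e,k}$ and $M_{e,k}$ are independent, and $\Pr[M_{e,k}]\ge1/2$ by \eqref{eq:miss}. If both occur, then $C_{e,k}$ or $W_{e,k}$ occurs. For $X\in\{V,C,W\}$, write $\Sigma_X=\frac1{L2^d}\sum_{k<L}\sum_eF(e)\Pr[X_{e,k}]$. Then
\begin{equation}\label{eq:three}
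\Sigma_V/2\le\Sigma_C+\Sigma_W.
\end{equation}

To bound $\Sigma_V$, apply item 2 of Lemma~\ref{lem:weights} to the random function $f'(x)=f(x^{[k]})$. In expectation, it differs from $f$ on at most $2^d\bar A$ points. Hence $\Sigma_V\ge\eps(f)/2-\bar A\ge\eps(f)/4$.

To bound $\Sigma_C$, note that each change along the walk from $y$ can cause $C_{e,k}$ for at most $\tau(e)-1$ values of $k$. So $\sum_{k<L}\Pr[C_{e,k}]\le(\tau(e)-1)A(y)$. By \eqref{eq:tau}, the bound on the load at $y$, and Claim~\ref{clm:changes},
\[
\Sigma_C\le\frac2{\pi2^d}\sum_{e=(x,y)}F(e)^2A(y)\le2\pi\bar A\le\frac{\eps(f)}{16}.
\]

To bound $\Sigma_W$, fix $x$, $k$, and $\tau$. Take $i\in J(x,\tau)$, the edge $e$ that leaves $x$ in direction $i$, and a position $l\in\{k+1,\dots,k+\tau\}$. Consider the event that $j_l=i$, that the other $\tau-1$ terms among $j_{k+1},\dots,j_{k+\tau}$ avoid $J(x,\tau)$, and that $f(x^{[k]})>f(x^{[k+\tau]})$. The point $x^{[k+\tau]}$ does not depend on the order of these $\tau$ terms, so the event has probability $\Pr[W_{e,k}]/d$. The events for different pairs $(i,l)$ are disjoint. Therefore,
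\[
\frac\tau d\sum_{e\text{ leaving }x,\ \tau(e)=\tau}\Pr[W_{e,k}]\le\Pr\big[f(x^{[k]})>f(x^{[k+\tau]})\big].
\]
The average of the right side over $x$ and $k<L$ is at most $2\rho_\tau$. By \eqref{eq:tau}, $\Sigma_W\le\frac{2\pi d}L\sum_\tau\rho_\tau$.

Substituting the three bounds into \eqref{eq:three} gives $\eps(f)/16\le\frac{2\pi d}L\sum_\tau\rho_\tau$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:tester}}

\begin{proof}
Algorithm~\ref{alg:tester} is nonadaptive and rejects only when it sees a violated pair. It makes $O(d/\eps)$ queries in the first branch and $O\big(\frac d{\eps L}\log(2L)\big)$ in the second. In both cases, this is $O(q^*(d,r,\eps))$.

Suppose $\eps(f)\ge\eps$. By \eqref{eq:main} for the Hamming cost, $|\cS_f^-|\ge2^d\eps(f)/(2\pi)$. So a uniform edge is violated with probability at least $\eps(f)/(\pi d)$. By this bound in the first branch, and by Lemma~\ref{lem:reject} in the second, the rejection probabilities of the independent trials sum to at least $2$. The algorithm accepts with probability at most $e^{-2}$.
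\end{proof}

\begin{observation}\label{obs:avg}
Suppose each trial of Algorithm~\ref{alg:tester} is run on a fresh sample $f$ from a distribution over functions with at most $r$ values, and $\EX[\eps(f)]\ge2\eps$. Then the algorithm rejects with probability at least $2/3$.
\end{observation}

Indeed, both lower bounds on the rejection probability are linear in $\eps(f)$ when $\eps(f)\ge\eps$, and $\EX\big[\eps(f)\mathbf 1[\eps(f)\ge\eps]\big]\ge\eps$.

\section{Testing Monotonicity on Hypergrids}\label{sec:grid}

We prove Theorem~\ref{thm:grid} by a reduction to the hypercube. Let $H=\sum_{h=1}^{n-1}1/h$. Sample a matching $M$ on $[n]$ as follows. Choose $h\in[n-1]$ with probability $1/(hH)$, and choose a uniform bit $\beta$. Match $a$ with $a+h$ whenever $\lfloor a/h\rfloor\equiv\beta\pmod2$ and $a+h\le n$. Then
\begin{equation}\label{eq:harm}
\Pr[(a,b)\in M]=\frac1{2H(b-a)}\qquad\text{for all }a<b.
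\end{equation}
Sorting a single array by comparisons with such harmonic probabilities was studied by Olesker-Taylor~\cite{OT}, and the walks of~\cite{BCS23b} use similar step lengths.

Independent copies $M_1,\dots,M_d$ of $M$ partition $[n]^d$ into \emph{cells} $C_1\times\dots\times C_d$, where each $C_i$ is a pair of $M_i$ or a point unmatched by $M_i$. Each cell is a hypercube of dimension at most $d$. Let $C$ be the cell containing an independent uniform point of $[n]^d$.

\begin{lemma}[Random Cells Retain the Distance]\label{lem:cell}
Let $K=\lceil2H\ln(4nd)\rceil$. Every $f\colon[n]^d\to\RR$ satisfies $\EX[\eps(f|_C)]\ge\eps(f)/(8K)$.
\end{lemma}

\begin{proof}
First let $f$ be Boolean, and put $N=\eps(f)\,n^d$. For a matching $M$, let $\T_i^M$ sort the two values at each pair of $M$, on every line in direction $i$. Item 2 of Claim~\ref{clm:sort} holds for this operator, with the same proof. For Boolean $u$, let $V_i(u)$ be the number of violated pairs that differ only in coordinate $i$, and let $V=\sum_iV_i$. We need three facts.

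\begin{enumerate}
\item \emph{If $j\ne i$, then $V_j(\T_i^Mu)\le V_j(u)$.} As in~\cite{DGLRRS}, compare the slices $x_j=a$ and $x_j=b$ for each $a<b$. Apply item 2 of Claim~\ref{clm:sort} to these two slices with $\Psi(z)=z_+$.
\item \emph{$\EX_M[V_i(\T_i^Mu)]=(1-\frac1{2H})V_i(u)$.} A line whose ones occupy the set $U\subseteq[n]$ has $\sum_{a\in U}(n-a)-\binom{|U|}2$ violated pairs. So swapping a violated pair $(a,b)$ lowers this number by exactly $b-a$. Now use \eqref{eq:harm}.
\item \emph{$u$ can be made monotone by changing at most $2V(u)$ values.} While $V>0$, apply some $\T_i^M$ that performs a swap. Each swap changes two values, and $V$ drops by at least the number of swaps. A function with $V=0$ is monotone.
\end{enumerate}

A \emph{round} is the random operator $B=\T_d^{M_d}\cdots\T_1^{M_1}$. Let $B_1,\dots,B_K$ be independent rounds, and set $f_0=f$ and $f_k=B_kf_{k-1}$. We have $V(f)\le ndN$ by Fact~\ref{fact:cover}. The first two facts give $\EX[V(f_K)]\le e^{-K/(2H)}ndN\le N/4$. The third gives $N\le\|f-f_K\|_1+2V(f_K)$. Hence $\EX\|f-f_K\|_1\ge N/2$.

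Rounds are nonexpansive, so $\|f-f_k\|_1\le\|f-B_kf\|_1+\|f-f_{k-1}\|_1$. Summing over $k$, we get $\EX\|f-Bf\|_1\ge N/(2K)$. Given the matchings of $B$, let $g$ agree on each cell with a closest monotone function to the restriction of $f$. Then $Bg=g$, so $\|f-Bf\|_1\le2\|f-g\|_1$. We may take $g$ to be Boolean, in which case $\EX\|f-g\|_1=n^d\,\EX[\eps(f|_C)]$. This proves $\EX[\eps(f|_C)]\ge\eps(f)/(4K)$.

For a non-monotone real-valued $f$, apply the Boolean decomposition~\cite[Theorem 1.3]{BKR} to the DAG whose edges are all pairs $x\prec y$ of $[n]^d$. It gives Boolean functions $h_1,\dots,h_m$ and disjoint sets $X_1,\dots,X_m\subseteq[n]^d$ with two properties: $\sum_l\eps(h_l)\ge\eps(f)/2$, and each pair violated by $h_l$ lies in $X_l$ and is violated by $f$. By Fact~\ref{fact:cover}, $\eps(f|_C)\ge\sum_l\eps(h_l|_C)$ for every cell $C$. Take expectations and use the Boolean case.
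\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:grid}]
View $f|_C$ as a function on $\cube$ by adding dummy variables, which does not change its distance to monotonicity. Run Algorithm~\ref{alg:tester} with proximity parameter $\eps/(16K)$, drawing a fresh cell for each trial. By Lemma~\ref{lem:cell} and Observation~\ref{obs:avg}, this is an $\eps$-tester. It makes $O(r\sqrt d\,K^2\eps^{-2}\log d)$ queries, and $K=O(\log n\log(nd))$.

For Boolean $f$, we use the domain reduction theorem of~\cite{BCS20}. It states that if $T_1,\dots,T_d$ are independent sorted multisets of $k$ independent uniform elements of $[n]$, then $f|_{T_1\times\dots\times T_d}$, viewed as a function on $[k]^d$, has expected distance to monotonicity at least $\eps(f)-O(d/k^{1/7})$. Take $k=O((d/\eps)^7)$ so that the loss is at most $\eps/2$. In each trial, draw a fresh subgrid and a fresh cell in it. The same argument applies with $\eps/2$ in place of $\eps$ and with $K=O(\log^2(d/\eps))$.
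\end{proof}

\section{Approximating the Distance to Monotonicity}\label{sec:approx}

Like the algorithm of~\cite{PRW}, ours estimates the size of a locally defined matching of violated edges. We use a fractional matching.

\begin{proof}[Proof of Theorem~\ref{thm:approx}]
Let $U(x)$ be the number of violated edges incident on $x$. Set $m(e)=1/\max(U(x),U(y))$ if $e=(x,y)$ is violated, and $m(e)=0$ otherwise. Let $\mu=2^{-d}\sum_em(e)$. The values $m(e)$ at each vertex sum to at most $1$, so $\mu\le\eps(f)$ by Fact~\ref{fact:cover}.

Every violated edge has $m(e)\ge1/d$, so $\EX_x[U(x)]\le2d\mu$. Let $F$ be the flow from Lemma~\ref{lem:weights}. By Cauchy--Schwarz,
\[
\frac{\eps(f)^2}4\le\Big(2^{-d}\sum_{e\in\cS_f^-}F(e)\Big)^2\le\mu\cdot2^{-d}\sum_{e=(x,y)}F(e)^2\big(U(x)+U(y)\big)\le\pi^2\mu\,\EX_x[U(x)]\le2\pi^2d\mu^2.
\]
Thus $\mu\le\eps(f)\le9\sqrt d\,\mu$.

For a uniform edge $e$, the value $m(e)\in[0,1]$ is determined by $2d$ nonadaptive queries and has mean $2\mu/d=\Omega(\alpha/d^{3/2})$. By Chebyshev's inequality, $O(d^{3/2}/\alpha)$ samples give an estimate $\hat\mu\in[\mu/2,2\mu]$ with probability at least $2/3$. The algorithm returns $18\sqrt d\,\hat\mu$.
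\end{proof}

\section{The Lower Bound for Testing Monotonicity}\label{sec:lower}

We now prove Theorem~\ref{thm:lower}. Since $\eps\ge2^{-d/2}$, we may assume that $d$ exceeds any fixed constant. A partial function into $[r]$ with no violated pair extends to a monotone function into $[r]$. So a tester with 1-sided error can reject only if its query set contains a violated pair. The main case of the theorem is the following.

\begin{lemma}\label{lem:lower}
Let $d$ be sufficiently large, $\eps\le1/800$, and $L=800\eps\sqrt d/(r-1)\ge64$. Let $Q\subseteq\cube$ be a random set of at most $q$ points. Suppose that, for every $\eps$-far $f\colon\cube\to[r]$, the set $Q$ contains a violated pair with probability at least $1/2$. Then $q=\Omega\big(\frac{d\log L}{\eps L}\big)$.
\end{lemma}

We construct one hard distribution for each of $\Omega(\log L)$ scales and show that an average query is useful at only $O(1)$ of them. The use of spanning forests to count the coordinates seen by a query set comes from~\cite{FLNRRS,BCPRS} and also underlies the lower bound of~\cite{BKR}. Baleshzar et al.~\cite{BCPRS} used many scales to gain a logarithmic factor for unateness testing.

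\subsection{The Hard Functions}

Let $W=2\sqrt d/(r-1)$, so that $L=400\eps W\le\min(W/2,\sqrt d)$. Let $\mathcal J=\{j\in\mathbb Z:\sqrt L\le2^j\le L/4\}$. This set is nonempty and has size $\Omega(\log L)$. For $j\in\mathcal J$, put
\[
\tau=2^j\ge8,\qquad p=\frac{L^2}{\tau^2d},\qquad\text{so that}\quad p\tau\le\frac{L^{3/2}}d\le d^{-1/4}.
\]
Sample $f\sim\mathcal D_j$ as follows. Let $D\subseteq[d]$ contain each coordinate independently with probability $p$. Independently, choose $\theta$ uniformly from $[0,W)$. The \emph{thresholds} are the $r-1$ numbers $\theta-\sqrt d+aW$ for $a=0,\dots,r-2$. Define
\[
\ell_D(x)=\sum_{i\notin D}\big(x_i-\tfrac12\big)-\tau\sum_{i\in D}\big(x_i-\tfrac12\big),\qquad f(x)=1+|\{\text{thresholds }t:t\le\ell_D(x)\}|.
\]
The expected number of thresholds in an interval $I$ is the length of $I\cap[-\sqrt d,\sqrt d]$ divided by $W$.

\begin{claim}\label{clm:far}
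A function $f\sim\mathcal D_j$ is $\eps$-far from monotone with probability at least $1/21$.
\end{claim}

\begin{proof}
We have $\EX|D|=L^2/\tau^2\in[16,L]$. By Chebyshev's inequality, with probability at least $8/9$ we have $L^2/(4\tau^2)\le|D|\le7L/4\le d/2$. Fix such a set $D$. Write $\ell_D=Y-\tau Z$, where $Y$ and $Z$ are the two sums in its definition. Let $b=L/8$. Call a setting of the coordinates outside $D$ \emph{critical} if $|Y-t|<b$ for some threshold $t$.

Consider the subcube given by a critical setting. Since $\EX Z^2=|D|/4$ and $\EX Z^4\le3(\EX Z^2)^2$, the Paley--Zygmund inequality shows that each of the events $Z\ge\sqrt{|D|}/4$ and $Z\le-\sqrt{|D|}/4$ has probability at least $3/32$. Also, $\tau\sqrt{|D|}/4\ge b$. So, on this subcube, $h=\mathbf 1[\ell_D\ge t]$ is nonincreasing and has mean $\gamma\in[3/32,29/32]$. By Harris's correlation inequality, $h$ differs from a monotone Boolean function with mean $\gamma'$ on at least a fraction $\gamma(1-\gamma')+(1-\gamma)\gamma'\ge3/32$ of the points. Since $h=\mathbf 1[f\ge a]$ for some $a$, the restriction of $f$ to the subcube is $3/32$-far from monotone.

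Let $c(\theta)$ be the fraction of critical settings. Each value of $Y$ has probability at most $\sqrt{2/d}$, so
\[
c(\theta)\le(r-1)(2b+1)\sqrt{2/d}\le9b/W\qquad\text{for every }\theta.
\]
With probability at least $3/4$, we have $|Y|\le\sqrt d$. In that case, $(Y-b,Y+b)\cap[-\sqrt d,\sqrt d]$ contains an interval of length $b<W$, which contains a threshold with probability $b/W$. Hence $\EX[c(\theta)]\ge3b/(4W)$. The two bounds imply that $c(\theta)\ge b/(4W)$ with probability at least $1/18$. When this happens, $\eps(f)\ge\frac3{32}\cdot\frac L{32W}\ge\eps$. Finally, $\frac89\cdot\frac1{18}\ge\frac1{21}$.
\end{proof}

\subsection{Charging Queries to Scales}

Fix a set $Q\subseteq\cube$. All distances between points are Hamming distances. Let $N_0=Q$. For $k\ge1$, let $N_k$ be a maximal subset of $N_{k-1}$ whose points are at distance at least $2^k$ from each other. A point of $N_{k-1}\setminus N_k$ has \emph{level} $k$, and we fix for it a \emph{parent} in $N_k$ at distance less than $2^k$. A point of $N_j$ is \emph{$j$-crowded} if another point of $N_j$ lies within distance $64\cdot2^j$. For $z\in Q$, define
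\[
w_j(z)=\begin{cases}2^k&\text{if $z$ has level $k\le j$},\\64\cdot2^j&\text{if $z$ is $j$-crowded},\\0&\text{otherwise}.\end{cases}
\]

\begin{claim}\label{clm:budget}
$\sum_{j\ge0}2^{-j}\sum_{z\in Q}w_j(z)\le1026\,|Q|$.
\end{claim}

\begin{proof}
The first case contributes at most $2$ for each point. For the second, consider a $j$-crowded point of $N_{j+8}$. It has another point of $N_j$ within distance $2^{j+6}$. The points of $N_{j+8}$ are at least $2^{j+8}$ apart, so this neighbor lies outside $N_{j+8}$ and is not within distance $2^{j+6}$ of any other point of $N_{j+8}$. Hence the total number of $j$-crowded points is at most $2|N_j\setminus N_{j+8}|$. Each point lies in $N_j\setminus N_{j+8}$ for at most $8$ values of $j$. So the second case contributes at most $64\cdot16\,|Q|$.
\end{proof}

\begin{claim}\label{clm:find}
If $|Q|\le d^2$ and $j\in\mathcal J$, then
\[
\Pr_{f\sim\mathcal D_j}[Q\text{ contains a violated pair}]\le O(1/d)+\frac{1000L^2}{dW}\cdot2^{-j}\sum_{z\in Q}w_j(z).
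\]
\end{claim}

\begin{proof}
Call $D$ \emph{typical} if, for every $m$, any two points of $Q$ at distance $m$ differ on at most $20+m/(2\tau)$ coordinates of $D$. Let $s$ be the least integer exceeding this bound. A given pair fails with probability at most $(emp/s)^s\le(2ep\tau)^s\le(2ed^{-1/4})^{21}$. There are at most $d^4$ pairs, so $D$ is typical with probability $1-O(1/d)$. For typical $D$ and $x,z\in Q$ at distance $m$,
\begin{equation}\label{eq:lip}
|\ell_D(x)-\ell_D(z)|\le\tfrac32m+20\tau.
\end{equation}

For $B\subseteq Q$, let $\capt(B)$ be the set of coordinates on which either (i) some point of $B$ of level at most $j$ differs from its parent, or (ii) two points of $B\cap N_j$ at distance at most $64\tau$ differ. Take a spanning forest of the graph formed by the pairs in (ii). Every coordinate of type (ii) changes along some edge of the forest. The number of these edges is at most the number of $j$-crowded points in $B$. Therefore,
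\begin{equation}\label{eq:cap}
|\capt(B)|\le\sum_{z\in B}w_j(z).
\end{equation}
Let $B(D,\theta)$ be the set of $z\in Q$ for which $\ell_D(z)$ is within $250\tau$ of a threshold. For fixed $D$, each $z$ belongs to it with probability at most $500\tau/W$.

Suppose $D$ is typical and $x\prec y$ is a violated pair in $Q$. We show that
\begin{equation}\label{eq:witness}
i\in\capt\big(B(D\setminus\{i\},\theta)\big)\quad\text{for some }i\in D.
\end{equation}
Let $x$ and $y$ differ on $m$ coordinates, $m'$ of which are in $D$. Since $\ell_D(x)>\ell_D(y)$, we have $m<(\tau+1)m'\le\frac98\tau\big(20+\frac m{2\tau}\big)$. Hence $m'\ge1$ and $m\le60\tau$. Fix $i\in D$ with $x_i\ne y_i$.

Follow parents from $x$ and from $y$ until they reach points $\hat x,\hat y\in N_j$. Levels increase along each of these two chains, so each chain has total length less than $2\tau$. Thus $\hat x$ and $\hat y$ are within distance $64\tau$, and all points of both chains are within distance $62\tau$ of $x$. By \eqref{eq:lip}, their values under $\ell_D$ are within $113\tau$ of $\ell_D(x)$. Some threshold lies between $\ell_D(y)$ and $\ell_D(x)$, so all these values are within $226\tau$ of it. Removing $i$ from $D$ changes each value by $(\tau+1)/2$. So both chains lie in $B(D\setminus\{i\},\theta)$. Coordinate $i$ changes along one of the chains or between $\hat x$ and $\hat y$. This proves \eqref{eq:witness}.

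The event $E_i=\{i\in\capt(B(D\setminus\{i\},\theta))\}$ is independent of whether $i\in D$. So the probability of \eqref{eq:witness} is at most
\[
\sum_i\Pr[i\in D,\ E_i]=\frac p{1-p}\sum_i\Pr[i\notin D,\ E_i]\le2p\,\EX\big|\capt(B(D,\theta))\big|\le\frac{1000\,p\tau}W\sum_{z\in Q}w_j(z),
\]
where the last step uses \eqref{eq:cap}. It remains to substitute $p\tau=2^{-j}L^2/d$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:lower}]
Since $L\ge64$, we have $1/\eps=O(\sqrt d)$. So we may assume $q\le d^2$. By Claim~\ref{clm:far}, for each $j\in\mathcal J$, the set $Q$ contains a pair violated by an independent $f\sim\mathcal D_j$ with probability at least $1/42$. Sum Claim~\ref{clm:find} over $j\in\mathcal J$, apply Claim~\ref{clm:budget}, and average over $Q$. This gives
\[
|\mathcal J|\Big(\frac1{42}-O(1/d)\Big)\le O\Big(\frac{L^2q}{dW}\Big)=O\Big(\frac{\eps Lq}d\Big).\qedhere
\]
\end{proof}

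\subsection{Proof of Theorem~\ref{thm:lower}}

\begin{proof}
Let the tester query a random set $Q$ of at most $q$ points, and let $L=800\eps\sqrt d/(r-1)$. If $L\ge64$, then Lemma~\ref{lem:lower} gives $q=\Omega(q^*(d,r,\eps))$. Suppose $L<64$. Since $q^*\le d/\eps$, it suffices to show that $q=\Omega(d/\eps)$.

If $800\eps\sqrt d\ge64$, apply Lemma~\ref{lem:lower} with $r'=1+\lfloor800\eps\sqrt d/64\rfloor\le r$ in place of $r$. The new value of $L$ is in $[64,128)$, so $q=\Omega(d/\eps)$.

Otherwise, let $d'=\lfloor d/2\rfloor$. Choose $k\ge1$ so that $\eps'=2^k\eps$ satisfies $64\le800\eps'\sqrt{d'}<128$. For large $d$, we have $\eps'\le1/800$, and hence $k\le d/2$. Write points of $\cube$ as $(x,y,z)$, where $x\in\{0,1\}^{d'}$ and $y\in\{0,1\}^k$. Given a Boolean function $f'$ on $\{0,1\}^{d'}$ and $a\in\{0,1\}^k$, let $f(x,y,z)$ be $f'(x)$ if $y=a$, be $1$ if $y\succ a$, and be $0$ otherwise. If $f'$ is $\eps'$-far from monotone, then $f$ is $\eps$-far. Every pair violated by $f$ has $y=a$ at both points and projects to a pair violated by $f'$.

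For uniform $a$, let $Q'=\{x:(x,a,z)\in Q\text{ for some }z\}$. Replace $Q'$ by the empty set if $|Q'|>6q/2^k$, which happens with probability at most $1/6$. Then $Q'$ satisfies the hypothesis of Lemma~\ref{lem:lower} with parameters $d'$, $\eps'$, and $r=2$. Hence $q/2^k=\Omega(d'/\eps')$, that is, $q=\Omega(d/\eps)$.
\end{proof}

\section{The Directed Poincar\'e Inequality on the Solid Cube}\label{sec:solid}

Since the constant in Theorem~\ref{thm:main} does not depend on the dimension, we can simulate each continuous coordinate by many bits.

\begin{proof}[Proof of Corollary~\ref{cor:solid}]
A Lipschitz function on $[0,1]^d$ is a uniform limit of smooth functions whose gradients converge to its gradient in $L^1$: extend it to $\RR^d$ and mollify. Both sides of the inequality pass to this limit, so we may assume that $f$ is smooth. Below, $f$ and $d$ are fixed and $m\to\infty$.

Let $a_k=\Pr[\mathrm{Bin}(m,1/2)\le k]$ for $-1\le k\le m$. Then $0<a_k-a_{k-1}\le1/\sqrt m$. Write $x\in\{0,1\}^{md}$ as $d$ blocks of $m$ bits, with Hamming weights $k_1(x),\dots,k_d(x)$. Define $a(x)=(a_{k_1(x)},\dots,a_{k_d(x)})$ and $f_m(x)=f(a(x))$.

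At most $m$ edges leave $x$ in block $i$. Each of them has $v_{f_m}(e)\le\big((-\partial_if(a(x)))_++o(1)\big)/\sqrt m$, uniformly in $x$. Apply \eqref{eq:lp} with $p=1$ and all edges red. We obtain a monotone $g_m$ with
\[
\EX_x|f_m(x)-g_m(x)|\le\pi\,\EX_x\|\nabla^-f(a(x))\|_2+o(1).
\]
Averaging $g_m$ over permutations within the blocks keeps it monotone and does not increase the left side. So we may assume $g_m(x)=G(k_1(x),\dots,k_d(x))$ for a monotone function $G$ on $\{0,\dots,m\}^d$.

For $s\in[0,1]$, let $\kappa(s)$ be the least $k\ge0$ with $s\le a_k$. The function $\kappa$ is nondecreasing, $|a_{\kappa(s)}-s|\le1/\sqrt m$, and $\kappa(s)\sim\mathrm{Bin}(m,1/2)$ for uniform $s$. Therefore, $g(z)=G(\kappa(z_1),\dots,\kappa(z_d))$ is monotone on $[0,1]^d$. By the uniform continuity of $f$ and $\nabla f$,
\[
\int_{[0,1]^d}|f(z)-g(z)|\,dz\le\pi\int_{[0,1]^d}\|\nabla^-f(z)\|_2\,dz+o(1).\qedhere
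\]
\end{proof}

\begin{thebibliography}{99}
\small

\bibitem{BCPRS} R. Baleshzar, D. Chakrabarty, R. K. S. Pallavoor, S. Raskhodnikova, and C. Seshadhri. Optimal unateness testers for real-valued functions: Adaptivity helps. \emph{ICALP}, 2017.

\bibitem{BL} L. Ben Efraim and F. Lust-Piquard. Poincar\'e type inequalities on the discrete cube and in the CAR algebra. \emph{Probab. Theory Related Fields}, 2008.

\bibitem{BCS20} H. Black, D. Chakrabarty, and C. Seshadhri. Domain reduction for monotonicity testing: A $o(d)$ tester for Boolean functions in $d$-dimensions. \emph{SODA}, 2020. arXiv:1811.01427.

\bibitem{BCS23a} H. Black, D. Chakrabarty, and C. Seshadhri. Directed isoperimetric theorems for Boolean functions on the hypergrid and an $\widetilde O(n\sqrt d)$ monotonicity tester. \emph{STOC}, 2023. arXiv:2211.05281.

\bibitem{BCS23b} H. Black, D. Chakrabarty, and C. Seshadhri. A $d^{1/2+o(1)}$ monotonicity tester for Boolean functions on $d$-dimensional hypergrids. \emph{FOCS}, 2023. arXiv:2304.01416.

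\bibitem{BKR} H. Black, I. Kalemaj, and S. Raskhodnikova. Isoperimetric inequalities for real-valued functions with applications to monotonicity testing. \emph{ICALP}, 2023. Theorem numbers refer to arXiv:2011.09441.

\bibitem{BKKM} M. Braverman, S. Khot, G. Kindler, and D. Minzer. Improved monotonicity testers via hypercube embeddings. \emph{ITCS}, 2023. arXiv:2211.09229.

\bibitem{CCRSW} D. Chakrabarty, X. Chen, S. Ristic, C. Seshadhri, and E. Waingarten. Monotonicity testing of high-dimensional distributions with subcube conditioning. \emph{STOC}, 2025. arXiv:2502.16355.

\bibitem{CS13} D. Chakrabarty and C. Seshadhri. Optimal bounds for monotonicity and Lipschitz testing over hypercubes and hypergrids. \emph{STOC}, 2013.

\bibitem{CS16} D. Chakrabarty and C. Seshadhri. An $o(n)$ monotonicity tester for Boolean functions over the hypercube. \emph{SIAM J. Comput.}, 2016.

\bibitem{CS25} D. Chakrabarty and C. Seshadhri. Directed hypercube routing, a generalized Lehman-Ron theorem, and monotonicity testing. \emph{ITCS}, 2025. arXiv:2409.02206.

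\bibitem{CCCPS} M. Chen, X. Chen, H. Cui, W. Pires, and J. Stockwell. Boolean function monotonicity testing requires (almost) $n^{1/2}$ queries. Preprint, 2025.

\bibitem{CST} X. Chen, R. A. Servedio, and L.-Y. Tan. New algorithms and lower bounds for monotonicity testing. \emph{FOCS}, 2014.

\bibitem{CWX} X. Chen, E. Waingarten, and J. Xie. Beyond Talagrand functions: New lower bounds for testing monotonicity and unateness. \emph{STOC}, 2017.

\bibitem{DGLRRS} Y. Dodis, O. Goldreich, E. Lehman, S. Raskhodnikova, D. Ron, and A. Samorodnitsky. Improved testing algorithms for monotonicity. \emph{RANDOM}, 1999.

\bibitem{FF} Y. Fei and R. Ferreira Pinto Jr. On the spectral expansion of monotone subsets of the hypercube. \emph{RANDOM}, 2025.

\bibitem{F23} R. Ferreira Pinto Jr. Directed Poincar\'e inequalities and $L^1$ monotonicity testing of Lipschitz functions. \emph{RANDOM}, 2023. arXiv:2307.02193.

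\bibitem{F24} R. Ferreira Pinto Jr. Directed isoperimetry and monotonicity testing: A dynamical approach. \emph{FOCS}, 2024.

\bibitem{FLNRRS} E. Fischer, E. Lehman, I. Newman, S. Raskhodnikova, R. Rubinfeld, and A. Samorodnitsky. Monotonicity testing over general poset domains. \emph{STOC}, 2002.

\bibitem{GGLRS} O. Goldreich, S. Goldwasser, E. Lehman, D. Ron, and A. Samorodnitsky. Testing monotonicity. \emph{Combinatorica}, 2000.

\bibitem{IVV} P. Ivanisvili, R. van Handel, and A. Volberg. Rademacher type and Enflo type coincide. \emph{Ann. of Math.}, 2020.

\bibitem{KMS} S. Khot, D. Minzer, and M. Safra. On monotonicity testing and Boolean isoperimetric-type theorems. \emph{SIAM J. Comput.}, 2018.

\bibitem{OT} S. Olesker-Taylor. A randomised approach to distributed sorting. arXiv:2502.05082, 2025.

\bibitem{PRW} R. K. S. Pallavoor, S. Raskhodnikova, and E. Waingarten. Approximating the distance to monotonicity of Boolean functions. \emph{Random Structures Algorithms}, 2022.

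\bibitem{Tal} M. Talagrand. Isoperimetry, logarithmic Sobolev inequalities on the discrete cube, and Margulis' graph connectivity theorem. \emph{Geom. Funct. Anal.}, 1993.

\end{thebibliography}

\end{document}
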